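\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\title[Exceptional projections of Ahlfors regular sets]{Exceptional projections of Ahlfors regular sets \\ and the exponent $3/4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\Hd}{\dim_{\mathrm{H}}}
\newcommand{\Pd}{\dim_{\mathrm{p}}}
\newcommand{\Bd}{\overline{\dim}_{\mathrm{B}}\,}
\DeclareMathOperator*{\avg}{avg}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
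\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\begin{document}

\begin{abstract}
Orponen asked whether the projections of an Ahlfors $s$-regular set $K \subset \R^{2}$ have Hausdorff dimension $\min\{s,1\}$ outside a zero-dimensional set of directions. The answer is no: for $s = 1$, the exceptional directions can have Hausdorff dimension one. What is true is that
\begin{displaymath} \Hd \pi_{\theta}(K) \geq s - s^{2}/4 \end{displaymath}
outside a zero-dimensional set of directions. For $s = 1$ the right hand side equals $3/4$, and this constant is the best possible.

The lower bound holds for every set, measurable or not, with positive Hausdorff measure and finite upper Minkowski content in dimension $s$. Its proof combines Orponen's combinatorial approach to the theorems of Lutz and Stull with a martingale argument. A second example settles a related question on the box dimension of projections of general compact sets.
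\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper answers a question of Orponen \cite[Question 1]{Or22} on the projections of Ahlfors regular sets. The answer is negative, and for sets of dimension one I find the sharp statement which takes the place of the expected one.

For $\theta \in \R$, write $\pi_{\theta}(x,y) := x + \theta y$. Up to scaling, these are the orthogonal projections of the plane, with one direction omitted. Hausdorff, packing and upper box dimension are denoted by $\Hd$, $\Pd$ and $\Bd$. Marstrand \cite{Mar} proved that $\Hd \pi_{\theta}(K) = \min\{\Hd K,1\}$ for almost every $\theta$, whenever $K \subset \R^{2}$ is Borel. For general Borel sets, the size of the exceptional set is now understood:

\begin{thm}[Ren--Wang \cite{RW}]\label{t:RW} Let $K \subset \R^{2}$ be a Borel set with $\Hd K = s$, and let $0 \leq \sigma \leq \min\{s,1\}$. Then
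\begin{displaymath} \Hd \{\theta \in \R : \Hd \pi_{\theta}(K) < \sigma\} \leq \max\{2\sigma - s,0\}. \end{displaymath}
\end{thm}

The case $\sigma = s/2$ is due to Bourgain \cite{Bo}. The estimate is sharp, by examples going back to Kaufman and Mattila \cite{KM}. Thus $s/2$ is all that can be guaranteed outside a zero-dimensional set of directions.

The sharp examples look very different at different scales. A closed set $K$ is \emph{Ahlfors $s$-regular} if it is the support of a measure $\mu$ with $\mu(B(z,r)) \sim r^{s}$ for all $z \in K$ and $0 < r \leq \operatorname{diam} K$. Orponen's question is whether such sets satisfy
\begin{equation}\label{question} \Hd \{\theta \in \R : \Hd \pi_{\theta}(K) < \min\{s,1\}\} = 0. \end{equation}
There has been good evidence for \eqref{question}. Much stronger results hold for self-similar sets, see Hochman \cite{Ho}. If $A,B \subset \R$ are regular of dimensions $\alpha$ and $\beta$, then $\Hd \pi_{\theta}(A \times B) \geq \alpha + \beta(1 - \alpha)/(2 - \alpha)$ outside a zero-dimensional set of directions \cite{Or22}. Orponen \cite{Or24} later proved \eqref{question} with $\Bd \pi_{\theta}(K)$ in place of $\Hd \pi_{\theta}(K)$, and Wu \cite{Wu} showed that for $\Pd \pi_{\theta}(K)$ there are only countably many exceptions. In the other direction, the set in \eqref{question} may be a dense $G_{\delta}$ set \cite{Or15}, and Orponen and Ren \cite{OR} found counterexamples at a single scale $\delta$ when the regularity constant is allowed to be $\delta^{-\epsilon}$. Neither example contradicts \eqref{question}. The following one does.

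\begin{thm}\label{t:example} There is a compact Ahlfors $1$-regular set $K \subset \R^{2}$ such that the sets $E(\sigma) := \{\theta \in [0,1] : \Hd \pi_{\theta}(K) \leq \sigma\}$ satisfy
\begin{displaymath} \Hd E(\sigma) \geq \tfrac{1}{3}\big(1 - 2\sqrt{1 - \sigma}\big) > 0, \qquad \tfrac{3}{4} < \sigma < 1, \end{displaymath}
and $\Hd E(\sigma) \to 1$ as $\sigma \nearrow 1$. In particular, $\Hd \{\theta : \Hd \pi_{\theta}(K) < 1\} = 1$. \end{thm}

Since $K$ has Ahlfors $s$-regular subsets for all $0 < s < 1$ by \cite{MS}, it follows that \eqref{question} fails for every $s \in (\tfrac{3}{4},1]$. The number $\tfrac{3}{4}$ cannot be lowered in Theorem \ref{t:example}:

\begin{thm}\label{t:main} Let $0 < s \leq 2$, and let $K \subset \R^{2}$ be a bounded set which can be covered by $\lesssim \delta^{-s}$ discs of radius $\delta$, for every $0 < \delta \leq 1$. Then there is a set $E \subset \R$ with $\Hd E = 0$ such that
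\begin{displaymath} \Hd \pi_{\theta}(A) \geq s - \frac{s^{2}}{4} \end{displaymath}
for all $\theta \in \R \setminus E$ and all sets $A \subset K$ with $\calH^{s}(A) > 0$. \end{thm}

Theorem \ref{t:main} applies to every bounded piece of an Ahlfors $s$-regular set. To my knowledge, the best previous bound for such sets was Bourgain's $s/2$. For a product of two $\alpha$-regular sets, the theorem gives $\alpha + \alpha(1 - \alpha)$, which improves on \cite{Or22}.

No measurability is assumed in Theorem \ref{t:main}. Its hypotheses are a quantitative form of the condition $\Hd K = \Pd K$, under which Lutz and Stull \cite{LS} extended Marstrand's theorem to arbitrary sets. The proof follows the scheme by which Orponen \cite{Or21} reproved their result.

Lutz and Stull also showed that $\Pd \pi_{\theta}(K) \geq \min\{\Hd K,1\}$ for almost every $\theta$, for every set $K$. It is suggested in \cite[Section 1]{Or24} that the exceptional set for the corresponding box dimension inequality might be zero-dimensional for all compact sets, regular or not. This is also false:

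\begin{thm}\label{t:box} There is a compact set $K \subset \R^{2}$ with $\Hd K = \Bd K = 1$ such that
\begin{displaymath} \Hd \{\theta \in [0,1] : \Bd \pi_{\theta}(K) \leq \sigma\} > 0, \qquad \tfrac{3}{4} < \sigma < 1. \end{displaymath}
\end{thm}

I do not know if Theorem \ref{t:main} is sharp for $s \notin \{1,2\}$. In particular, \eqref{question} might still be true for $s \leq \tfrac{3}{4}$. I make no claim that the lower bound for $\Hd E(\sigma)$ in Theorem \ref{t:example} is optimal.

\subsection{Notation} Here $\N = \{1,2,\ldots\}$, logarithms are in base $2$, and $e(x) := \exp(2\pi i x)$. The family of half-open dyadic squares (or intervals) of side $2^{-t}$ is $\calD_{t}$, and $N_{t}(A)$ is the number of its members which meet $A$. Cardinality is denoted by $|\cdot|$, and $\calH^{s}_{\infty}$ is the $s$-dimensional Hausdorff content. The residue $i \bmod p$ lies in $\{0,\ldots,p - 1\}$. The notation $a \lesssim b$ means $a \leq Cb$, where $C$ does not depend on the scale, and $a \sim b$ means $a \lesssim b \lesssim a$. Shannon entropy is denoted by $H$; see \cite{CT} for its basic properties.

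\subsection{Proof outlines} This subsection is informal. The set in Theorem \ref{t:example} makes one binary choice at each scale $2^{-i}$. The choice is vertical if $i$ lies in a set $F \subset \N$, and horizontal otherwise. Suppose that $F$ is the first half of every period of length $p$, and that the binary digits of $\theta$ sit near the middle of the periods. Then multiplication by $\theta$ moves the vertical digits on top of the horizontal ones, and the projection has dimension about $\tfrac{1}{2}$. Carries destroy this picture at depth exponential in $p$. A second, exponentially longer, period keeps half of the loss alive until a doubly exponential depth. This leaves enough independent scales to treat every possible beginning of $\theta$ in turn, and the projection has dimension about $1 - \tfrac{1}{2} \cdot \tfrac{1}{2}$.

For Theorem \ref{t:main}, the scheme of \cite{Or21} has three steps. One removes the squares in which $K$ is too concentrated, proves a discretised projection theorem whose exceptional directions serve all large subsets at once, and locates a scale by pigeonholing Hausdorff content. At scale $2^{-n}$, the discretised theorem will only save a power of $n$. This is enough, because it suffices to consider a geometric progression of values of $n$.

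To prove the discretised theorem, let $X = (x,y)$ be a random point of $K$. Try to predict the digits of $\pi_{\theta}(X)$ after position $t$ from the earlier ones, and from the square of side $2^{j - t}$ containing $X$. The predictions form a martingale in $j$, so they barely change at most values of $j$. Choose such a $j$ for two directions $\theta,\theta'$ whose distance is somewhat below $2^{-j}$. The two projections differ by $(\theta' - \theta)y$. If $y$ is uncertain, then the predicted distribution is nearly invariant under a small translation, so it is nearly uniform. Suppose that this happens at a proportion $\lambda$ of the scales. The projection has dimension $1$ at those scales and at least $s/2$ at the others, while the fibres have dimension at most $\lambda s/2$. Eliminating $\lambda$ gives $s - s^{2}/4$.

The idea that branching in the fibres forces the projections in nearby directions to be uniform is present in \cite{Or22,Or24,Wu}, and \cite{Or22,Or24} end with a similar count of scales. Those arguments rest on inverse theorems for convolutions, in the spirit of \cite{Ho}. The martingale replaces the inverse theorem, and its polynomial error term is what gives access to Hausdorff dimension.

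\section{Discretised projections}\label{s:discrete}

Most of this section is devoted to the next proposition. Its first hypothesis says that $P$ is a $(2^{-n},s)$-set in the sense of Katz and Tao \cite{KT}.

\begin{prop}\label{p:discrete} Let $0 < s \leq 2$ and $\kappa,\epsilon \in \{\tfrac{1}{10},\tfrac{1}{11},\ldots\}$, and write $c := 10^{-4}\kappa \epsilon^{2}$. The following holds for all $n \geq n_{0}(s,\kappa,\epsilon)$. Let $P \subset [0,1)^{2}$ be a finite set such that
\begin{equation}\label{hyp} |P \cap Q| \leq n^{c}2^{s(n - t)} \quad \text{and} \quad N_{t}(P) \leq n^{c}2^{st}, \qquad 0 \leq t \leq n, \ Q \in \calD_{t}. \end{equation}
Let $\Theta$ be the set of those $\theta \in [0,1)$ for which some $P' \subset P$ satisfies
\begin{equation}\label{bad} |P'| \geq n^{-c}2^{sn} \quad \text{and} \quad N_{n}(\pi_{\theta}(P')) \leq 2^{(s - s^{2}/4 - 4\epsilon)n}. \end{equation}
Then $\calH^{\kappa}_{\infty}(\Theta) \leq n^{-c}$. \end{prop}

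Fix the data of the proposition. Until its proof is complete, $n$ is large, and implicit constants and $o(1)$ terms depend only on $s,\kappa,\epsilon$. Write
\begin{displaymath} w := \lfloor \tfrac{\epsilon}{20} \log n \rfloor, \qquad W := w/\epsilon, \qquad \Lambda := n^{2c}, \qquad \rho := 2^{-\kappa \epsilon w/4}. \end{displaymath}
Then $2^{W} \leq n^{1/20}$ and $\Lambda \leq \rho^{-1/25}$. We may assume that $|P| \geq n^{-c}2^{sn}$, since otherwise $\Theta = \emptyset$. The uniform probability measure $\mu$ on $P$ then satisfies
\begin{equation}\label{frostman} \mu(Q) \leq \Lambda 2^{-st}, \qquad 0 \leq t \leq n, \ Q \in \calD_{t}, \end{equation}
and $\mu(P') \geq \Lambda^{-1}$ for every $P'$ as in \eqref{bad}. Let $X = (x,y)$ be a random point with law $\mu$, and let $Q_{t} \in \calD_{t}$ be the square containing $X$.

\begin{definition}[Heavy tubes] Let $m \in \{w,W\}$ and $0 \leq t \leq n - m$. A \emph{$(\theta,t,m)$-tube} is a set $Q \cap \pi_{\theta}^{-1}(I)$, where $Q \in \calD_{t}$ is a square and $I \in \calD_{t + m}$ is an interval. The tube is \emph{heavy} if its $\mu$ measure exceeds $2^{-st - (s/2 - \epsilon)m}$. Let $\Theta_{1}$ consist of those $\theta \in [0,1)$ such that
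\begin{displaymath} \avg_{0 \leq t \leq n - m} \Prob(X \text{ lies in a heavy $(\theta,t,m)$-tube}) > \rho \end{displaymath}
for $m = w$ or for $m = W$. \end{definition}

The first lemma is a robust form of the elementary bound $s/2$.

\begin{lemma}\label{l:heavy} $\calH^{\kappa}_{\infty}(\Theta_{1}) \leq \tfrac{1}{2}n^{-c}$. \end{lemma}

\begin{proof} Fix $m$ and $t$, and let $|\theta - \theta'| \geq 2^{-\epsilon w}$. By \eqref{frostman}, a square in $\calD_{t}$ contains at most $\Lambda 2^{(s/2 - \epsilon)m}$ heavy tubes in each of the two directions. The intersection of a $(\theta,t,m)$-tube and a $(\theta',t,m)$-tube meets $\lesssim 2^{\epsilon w}$ squares of $\calD_{t + m}$. So the probability that $X$ lies in heavy tubes of both directions is
\begin{displaymath} \lesssim \Lambda 2^{st} \cdot \Lambda^{2}2^{(s - 2\epsilon)m} \cdot 2^{\epsilon w} \cdot \Lambda 2^{-s(t + m)} \leq \Lambda^{4}2^{-\epsilon w}, \end{displaymath}
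which is at most $\rho^{2}/2$ for large $n$. The same is true when $t$ is chosen at random.

By Cauchy--Schwarz, there can be at most $2/\rho$ events of probability $> \rho$ whose pairwise intersections have probability $\leq \rho^{2}/2$. Hence $\Theta_{1}$ is covered by $4/\rho$ intervals of radius $2^{-\epsilon w}$, and $\calH^{\kappa}_{\infty}(\Theta_{1}) \lesssim \rho^{-1}2^{-\kappa \epsilon w} = \rho^{3}$. \end{proof}

Next comes the martingale. Let $\calT := \N \cap [\sqrt{n},n - W]$. From now on, $\avg_{t}$ means the average over $t \in \calT$. Let $Z$ be uniformly distributed on $[0,1]$ and independent of $X$. For $t \in \calT$, for integers $0 \leq j \leq \sqrt{n}$, and for $k \in \Z$, set
\begin{displaymath} Y_{t}^{\theta} := 2^{t}\pi_{\theta}(X) + Z \quad \text{and} \quad M^{\theta}_{t,j}(k) := \E\big[e(k2^{t}\pi_{\theta}(X)) \mid Q_{t - j},Y_{t}^{\theta}\big]. \end{displaymath}
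Thus $Y_{t}^{\theta}$ is a noisy observation of the first $t$ digits of $\pi_{\theta}(X)$. The noise makes it stable under small changes of $\theta$.

\begin{definition}[Steady indices] An integer $j \in [W,\sqrt{n}]$ is \emph{steady for $\theta$} if
\begin{equation}\label{steady} \avg_{t} \sum_{k = 1}^{2^{W}} \E\big|M^{\theta}_{t,j - W}(k) - M^{\theta}_{t,j}(k)\big|^{2} \leq 2^{-2W}. \end{equation}
\end{definition}

\begin{lemma}\label{l:pair} Let $b := 8/\kappa$, and let $\Theta' \subset [0,1)$ satisfy $\calH^{\kappa}_{\infty}(\Theta') \geq \tfrac{1}{2}n^{-c}$. Then there exist $\theta,\theta' \in \Theta'$ and an index $j$, steady for both of them, such that
\begin{equation}\label{distance} 2^{-b} < 2^{j + W + 1}|\theta - \theta'| \leq 1. \end{equation}
\end{lemma}

\begin{proof} For fixed $\theta,t,k$, the variables $M^{\theta}_{t,j}(k)$ form a reversed martingale in $j$, bounded by $1$. Its increments are orthogonal. Summing over each residue class modulo $W$ separately, we see that the sum over $j$ of the left hand side of \eqref{steady} is at most $W2^{W}$. So at most $W2^{3W} \leq n^{1/5}$ integers in $[W,\sqrt{n}]$ fail to be steady for $\theta$.

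Let $L := \lfloor \sqrt{n}/b \rfloor$. Let $\mathcal{I}(\theta)$ be the set of those $i \in \{0,\ldots,L - 1\}$ for which $ib - W - 1$ is not a steady index for $\theta$. Then $|\mathcal{I}(\theta)| \leq 2n^{1/5}$.

Assume that the lemma fails. Fix one of the at most $2^{L}$ values $\mathcal{I}$ of $\mathcal{I}(\theta)$, and consider the points $\theta \in \Theta'$ with $\mathcal{I}(\theta) = \mathcal{I}$. If $i \notin \mathcal{I}$, any two such points in a common interval of $\calD_{ib}$ are within $2^{-(i + 1)b}$ of each other. So, inside that interval, they occupy at most two intervals of $\calD_{(i + 1)b}$. If $i \in \mathcal{I}$, they occupy at most $2^{b}$. Consequently,
\begin{displaymath} \calH^{\kappa}_{\infty}(\Theta') \leq 2^{L} \cdot 2^{L} \cdot 2^{2bn^{1/5}} \cdot 2^{-\kappa bL} = 2^{2bn^{1/5} - 6L} < \tfrac{1}{2}n^{-c}, \end{displaymath}
a contradiction. \end{proof}

Fix $\theta,\theta'$ and $j$ as in the conclusion of Lemma \ref{l:pair}. For $t \in \calT$, abbreviate $r := t - j$, and let $\calG_{t}$ be the $\sigma$-algebra generated by $Q_{r}$ and $Y_{t}^{\theta}$. Let $I_{m} \in \calD_{m}$ be the interval containing $\pi_{\theta}(X)$. Write $y_{0}$ for the height of the bottom side of $Q_{r}$, and let
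\begin{displaymath} V := 2^{r}(y - y_{0}) \in [0,1). \end{displaymath}
The event that $y$ is still uncertain, given $\calG_{t}$, is
\begin{displaymath} B_{t} := \big\{\Prob(|V - v| > 2^{-w} \mid \calG_{t}) \geq 2^{-w} \text{ for every } v \in \R \big\}. \end{displaymath}
The conditional law of $X$ given $\calG_{t}$ takes only finitely many values, so there are no measurability issues, and $B_{t} \in \calG_{t}$. The next lemma says that on $B_{t}$ the projection is close to uniform for the following $W$ scales.

\begin{lemma}\label{l:uniform} With the notation above,
\begin{displaymath} \avg_{t} \E\Big[\mathbf{1}_{B_{t}} \max_{I \in \calD_{t + W}} \Prob(I_{t + W} = I \mid \calG_{t})\Big] \lesssim W2^{2w - W}. \end{displaymath}
\end{lemma}

\begin{proof} Fix $t \in \calT$ and $1 \leq k \leq 2^{W}$. Write $Q := Q_{r}$, $Q^{+} := Q_{r + W}$, and $\gamma := 2^{j}(\theta' - \theta)$. By \eqref{distance}, we have $|\gamma| \sim 2^{-W}$ and $|k\gamma| \leq \tfrac{1}{2}$. Set
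\begin{displaymath} U := 2^{t}\pi_{\theta}(X), \qquad U' := U + \gamma V, \qquad Y := U + Z, \qquad Y' := U' + Z. \end{displaymath}
Choose Borel functions $f,f'$, bounded by $1$ everywhere, such that
\begin{displaymath} f(Q,Y) = \E[e(kU) \mid Q,Y] \quad \text{and} \quad f'(Q,Y') = \E[e(kU') \mid Q,Y']. \end{displaymath}
Let $d$ and $d'$ be the $L^{2}$ norms of the increments $M_{t,j - W}(k) - M_{t,j}(k)$ for $\theta$ and $\theta'$, respectively. Note that $U'$ differs from $2^{t}\pi_{\theta'}(X)$ by a function of $Q$, and that $Q$ is a function of $Q^{+}$. Therefore, for every Borel function $g$ with $|g| \leq 1$,
\begin{align}
\E[e(kU)g(Q^{+},Y)] & = \E[f(Q,Y)g(Q^{+},Y)] + O(d), \label{first} \\
\E[e(kU')g(Q^{+},Y')] & = \E[f'(Q,Y')g(Q^{+},Y')] + O(d'). \label{second}
\end{align}

Given $X$, the variables $Y$ and $Y'$ are uniformly distributed on two unit intervals which differ by a translation of length at most $|\gamma|$. So we may replace $Y'$ by $Y$ on both sides of \eqref{second}, at the cost of an error $O(2^{-W})$. Moreover, $V^{+} := 2^{-W}\lfloor 2^{W}V \rfloor$ is a function of $Q^{+}$, and
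\begin{displaymath} e(kU') = e(kU)e(k\gamma V^{+}) + O(2^{-W}). \end{displaymath}
Apply \eqref{first} to the function $e(k\gamma V^{+})g$ and compare with \eqref{second}. This gives
\begin{displaymath} \E\big[\big(f(Q,Y)e(k\gamma V^{+}) - f'(Q,Y)\big)g(Q^{+},Y)\big] = O(d + d' + 2^{-W}). \end{displaymath}
Taking the supremum over $g$, and then replacing $V^{+}$ by $V$, we arrive at
\begin{equation}\label{drift} \E\big|f(Q,Y)e(k\gamma V) - f'(Q,Y)\big| \lesssim d + d' + 2^{-W}. \end{equation}

Now condition on a value of $(Q,Y)$ for which $B_{t}$ occurs, so that $f$ and $f'$ become constants. Let $v \in [0,1]$ minimise $|fe(k\gamma v) - f'|$. Since $|k\gamma| \leq \tfrac{1}{2}$,
\begin{displaymath} 2|fe(k\gamma V) - f'| \geq |f||e(k\gamma V) - e(k\gamma v)| \geq 4|f||k\gamma||V - v|. \end{displaymath}
The conditional expectation of $|V - v|$ is at least $2^{-2w}$, by the definition of $B_{t}$. Since $f(Q,Y) = M^{\theta}_{t,j}(k)$, it follows from \eqref{drift} that
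\begin{displaymath} \E\big[\mathbf{1}_{B_{t}}|M^{\theta}_{t,j}(k)|\big] \lesssim \frac{2^{2w + W}}{k}(d + d' + 2^{-W}). \end{displaymath}
The averages of $d$ and $d'$ over $t$ are at most $2^{-W}$, by \eqref{steady}. Thus
\begin{displaymath} \avg_{t} \E\Big[\mathbf{1}_{B_{t}} \sum_{|k| \leq 2^{W}} |M^{\theta}_{t,j}(k)|\Big] \lesssim 1 + \sum_{k = 1}^{2^{W}} \frac{2^{2w}}{k} \lesssim W2^{2w}. \end{displaymath}
Finally, the indicator function of an interval of length $2^{-W}$ is at most a constant times $2^{-W}$ times a translate of the Fej\'er kernel of order $2^{W}$. Hence
\begin{displaymath} \Prob(I_{t + W} = I \mid \calG_{t}) \lesssim 2^{-W}\sum_{|k| \leq 2^{W}} |M^{\theta}_{t,j}(k)|, \qquad I \in \calD_{t + W}, \end{displaymath}
and the lemma follows. \end{proof}

\begin{proof}[Proof of Proposition \ref{p:discrete}] Assume that $\calH^{\kappa}_{\infty}(\Theta) > n^{-c}$. By Lemma \ref{l:heavy}, we may apply Lemma \ref{l:pair} to $\Theta \setminus \Theta_{1}$. Let $\theta,\theta',j$ be the outcome, and keep the notation introduced before Lemma \ref{l:uniform}. Let $P'$ satisfy \eqref{bad} for $\theta$, and let $\Prob' := \Prob(\,\cdot \mid X \in P')$. Then $\Prob' \leq \Lambda \Prob$, and under $\Prob'$ the variable $Z$ is still uniform and independent of $X$. All entropies below are computed with respect to $\Prob'$. Define
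\begin{displaymath} h := H(I_{n})/n \quad \text{and} \quad \lambda := \avg_{t} \Prob'(B_{t}). \end{displaymath}
We claim that
\begin{align}
h & \geq \lambda + (1 - \lambda)\tfrac{s}{2} - 3\epsilon - o(1), \label{claim1} \\
h & \geq s - \lambda \tfrac{s}{2} - 2\epsilon - o(1). \label{claim2}
\end{align}
Adding these with the weights $\tfrac{s}{2}$ and $1 - \tfrac{s}{2}$ eliminates $\lambda$, and gives
\begin{displaymath} h \geq s - s^{2}/4 - 3\epsilon - o(1). \end{displaymath}
This contradicts \eqref{bad}, because $H(I_{n}) \leq \log N_{n}(\pi_{\theta}(P'))$.

\emph{Proof of \eqref{claim1}.} Let $\iota_{t}$ be the value of $-\log \Prob'(I_{t + W} = I \mid \calG_{t})$ at $I = I_{t + W}$. Its $\Prob'$ expectation is $H(I_{t + W} \mid \calG_{t})$. The event $\{\iota_{t} \leq a\}$ says that $I_{t + W}$ belongs to a list of at most $2^{a}$ intervals, determined by $Q_{r}$ and $Y_{t}^{\theta}$. Lemma \ref{l:uniform} therefore yields
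\begin{equation}\label{list1} \avg_{t} \Prob(B_{t} \cap \{\iota_{t} \leq W - 3w\}) \lesssim W2^{-w}. \end{equation}

Next take $a := (\tfrac{s}{2} - 2\epsilon)W$. The square $Q_{t}$ has at most $\Lambda 2^{st}$ possible values. It determines $Q_{r}$, and it confines $Y_{t}^{\theta}$ to an interval of length $3$. The density of $Y_{t}^{\theta}$ given $X$ is at most $1$. Summing over the values of $Q_{t}$ and integrating over the values of $Y^{\theta}_{t}$, we find that
\begin{equation}\label{list2} \begin{split} & \Prob(\iota_{t} \leq a \text{ and the $(\theta,t,W)$-tube of $X$ is not heavy}) \\ & \qquad \leq 3\Lambda 2^{st} \cdot 2^{a} \cdot 2^{-st - (s/2 - \epsilon)W} = 3\Lambda 2^{-\epsilon W}. \end{split} \end{equation}
Since $\theta \notin \Theta_{1}$, the average probability that the tube is heavy is $\lesssim \rho$. This bound, \eqref{list1} and \eqref{list2} all remain $o(1)$ after multiplication by $\Lambda$. As $\iota_{t} \geq 0$, we obtain
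\begin{displaymath} \avg_{t} H(I_{t + W} \mid \calG_{t}) \geq \big(\lambda + (1 - \lambda)\tfrac{s}{2} - 3\epsilon - o(1)\big)W. \end{displaymath}
The value of $Y_{t}^{\theta}$ leaves at most two possibilities for $I_{t}$, so
\begin{displaymath} H(I_{t + W} \mid \calG_{t}) \leq H(I_{t + W} \mid I_{t}) + 1 = H(I_{t + W}) - H(I_{t}) + 1. \end{displaymath}
The sum of $H(I_{t + W}) - H(I_{t})$ over $t \in \calT$ is at most $WH(I_{n})$. Since $|\calT| = (1 - o(1))n$, this proves \eqref{claim1}.

\emph{Proof of \eqref{claim2}.} For $t \in \calT$, we make a $\calG_{t}$-measurable list of candidates for the square $Q_{r + w}$. Note that $Y_{t}^{\theta}$ determines $\pi_{\theta}(X)$ up to an error $2^{-t} \leq 2^{-(r + w)}$.

If $B_{t}$ does not occur, choose $v$ with $\Prob(|V - v| > 2^{-w} \mid \calG_{t}) < 2^{-w}$. List the squares compatible with $Q_{r}$, with $Y_{t}^{\theta}$, and with $|V - v| \leq 2^{-w}$. There are $O(1)$ of them.

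If $B_{t}$ occurs, consider the at most two $(\theta,r,w)$-tubes in $Q_{r}$ which are compatible with $Y_{t}^{\theta}$, and discard the heavy ones. List the squares of $\calD_{r + w}$ whose intersection with one of the remaining tubes has $\mu$ measure at least $2^{-\epsilon w - s(r + w)}$. There are at most $2 \cdot 2^{(s/2 + 2\epsilon)w}$ of them.

At most $\Lambda 2^{s(r + w)}$ squares of $\calD_{r + w}$ meet $P$, and each meets at most three $(\theta,r,w)$-tubes. Using $\theta \notin \Theta_{1}$ again,
\begin{displaymath} \avg_{t} \Prob'(Q_{r + w} \text{ is not listed}) \lesssim \Lambda(2^{-w} + \rho + \Lambda 2^{-\epsilon w}) = o(1). \end{displaymath}
In any case, $Q_{r}$ leaves only $4^{w}$ possibilities for $Q_{r + w}$. It follows that
\begin{equation}\label{fibre} \avg_{t} H(Q_{r + w} \mid \calG_{t}) \leq \big(\lambda \tfrac{s}{2} + 2\epsilon + o(1)\big)w. \end{equation}

Given $(Q_{r},I_{t})$, the variable $Y_{t}^{\theta}$ lies in an interval of length $2$, so its differential entropy is at most $1$. Given $X$, its differential entropy is $0$. Hence the mutual information of $X$ and $Y_{t}^{\theta}$ given $(Q_{r},I_{t})$ is at most $1$, and
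\begin{displaymath} H(Q_{r + w} \mid Q_{r},I_{n}) \leq H(Q_{r + w} \mid Q_{r},I_{t}) \leq H(Q_{r + w} \mid \calG_{t}) + 1. \end{displaymath}
The left hand side equals $\psi(r + w) - \psi(r)$, where $\psi(m) := H(Q_{m} \mid I_{n})$. We have $\psi(0) = 0$ and $0 \leq \psi(m + 1) - \psi(m) \leq 2$. As $t$ runs through $\calT$, the index $r$ runs through an interval containing all but $O(\sqrt{n})$ of the integers in $[0,n]$. So \eqref{fibre} implies
\begin{displaymath} H(Q_{n} \mid I_{n}) \leq \big(\lambda \tfrac{s}{2} + 2\epsilon + o(1)\big)n. \end{displaymath}
On the other hand, $H(I_{n}) + H(Q_{n} \mid I_{n}) \geq H(Q_{n}) \geq sn - 2\log \Lambda$ by \eqref{frostman}. This proves \eqref{claim2}, and the proposition. \end{proof}

The section closes with the tools needed for the examples. For $S \subset \N$, write
\begin{displaymath} C(S) := \Big\{\sum_{i \in S} \omega_{i}2^{-i} : \omega_{i} \in \{0,1\}\Big\}. \end{displaymath}
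It is well known that $\Hd C(S)$ and $\Bd C(S)$ are the lower and upper asymptotic densities of $S$, see \cite[Chapter 1]{BP}.

\begin{lemma}\label{l:digits} Let $G \subset \N$ and $M,n \in \N$. Assume that $G \cap [1,n]$ is a union of at most $R$ intervals of integers. Then
\begin{displaymath} N_{n}\Big(\Big\{\sum_{m \in G} c_{m}2^{-m} : c_{m} \in \{0,\ldots,M\}\Big\}\Big) \leq 2M^{R + 1}2^{|G \cap [1,n]|}. \end{displaymath}
\end{lemma}

\begin{proof} The sum over an interval $[m_{1},m_{2}]$ is a multiple of $2^{-m_{2}}$ in $[0,M2^{1 - m_{1}})$, so it takes at most $M2^{m_{2} - m_{1} + 1}$ values. The sum over $m > n$ lies in $[0,M2^{-n}]$. \end{proof}

\section{Proofs of the main theorems}

\subsection{Proof of Theorem \ref{t:example}} Given $F \subset \N$ and numbers $a_{i} \in [0,1]$, $i \in F$, let $K$ consist of the points
\begin{displaymath} z(\omega) := \sum_{i \notin F} \omega_{i}2^{-i}(1,0) + \sum_{i \in F} \omega_{i}2^{-i}(-a_{i},1), \qquad \omega \in \{0,1\}^{\N}. \end{displaymath}
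Every such set is compact and Ahlfors $1$-regular. Indeed, let $\mu$ be the law of $z(\omega)$ for independent fair digits $\omega_{i}$. The digits after position $m$ contribute $O(2^{-m})$, so $\mu(B(z,2^{-m})) \gtrsim 2^{-m}$ for $z \in K$. For the upper bound, truncate the series at position $m$. The second coordinate then lies in $2^{-m}\Z$, and it determines the digits in $F \cap [1,m]$. Once these are known, the first coordinate lies in a fixed coset of $2^{-m}\Z$, and it determines the other digits. So only $O(1)$ words of length $m$ contribute to a disc of radius $2^{-m}$.

It remains to choose $F$ and the numbers $a_{i}$. We record that
\begin{equation}\label{projection} \pi_{\theta}(z(\omega)) = \sum_{i \notin F} \omega_{i}2^{-i} + \sum_{i \in F} (\theta - a_{i})\omega_{i}2^{-i}. \end{equation}

\emph{The directions.} Call $(\phi,\beta,d)$ \emph{admissible} if $\phi,\beta$ are positive dyadic rationals with $\tau := 1 - 2\phi - \beta > 0$, and either $d = 3$, or $d = 2$ and $\tau < \beta$. Fix such a triple, and define
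\begin{displaymath} p_{k + 1} := 2^{\beta p_{k}}, \qquad k \geq 0. \end{displaymath}
Here $p_{0}$ is a power of $2$, so large that the sequence increases, that $\phi p_{k}$ and $\beta p_{k}$ are integers, and that $p_{k}$ divides $\phi p_{k + 1}$. Let $T := \bigcup_{k} T_{k}$, where
\begin{displaymath} T_{k} := \{t \in \N \cap [p_{k},p_{k + 1}) : (\phi + \beta)p_{k} \leq t \bmod p_{k} < (1 - \phi)p_{k}\}. \end{displaymath}
If $m \in [p_{k},p_{k + 1}]$ is a multiple of $p_{k}$, then $|T \cap [1,m)| = \tau(m - p_{0})$. The density of $T$ in $[1,m)$ is therefore asymptotically smallest at $m = (1 + \phi + \beta)p_{k}$, and
\begin{equation}\label{dimT} \Hd C(T) = \frac{\tau}{1 + \phi + \beta}. \end{equation}
We will arrange that
\begin{equation}\label{goal} \Hd \pi_{\theta}(K) \leq 1 - \phi^{d}, \qquad \theta \in C(T). \end{equation}

\emph{One stage of the construction.} Let $k$ be large, let $L := 2^{\tau p_{k}}$, and list the elements of $C(T \cap [1,p_{k}))$ as $\alpha_{1},\ldots,\alpha_{L}$, with repetitions allowed. Set
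\begin{displaymath} n_{h} := 2^{kh}p_{k + d - 1}, \qquad 0 \leq h \leq L. \end{displaymath}
Then $n_{L} \leq p_{k + d}$ for large $k$. In fact, this inequality reads
\begin{displaymath} k2^{\tau p_{k}} + \log p_{k + d - 1} \leq \beta p_{k + d - 1}. \end{displaymath}
It holds for $d = 2$ because $\tau < \beta$, and for $d = 3$ because $p_{k + 2}$ is doubly exponential in $p_{k}$. Write
\begin{displaymath} F_{l} := \{i \in \N : i \bmod p_{l} < \phi p_{l}\} \quad \text{and} \quad F^{*} := F_{k} \cap \ldots \cap F_{k + d - 1}. \end{displaymath}
The stage consists of the following prescriptions: $F$ agrees with $F^{*}$ on $(n_{0},n_{L}]$, and $a_{i} := \alpha_{h}$ for $i \in F \cap (n_{h - 1},n_{h}]$.

Let $\theta = \sum_{t \in T} \theta_{t}2^{-t} \in C(T)$. Choose $h$ such that $\alpha_{h}$ is the sum of the terms with $t < p_{k}$, and put $n := n_{h}$. We claim that, regardless of the choices made outside $(n_{0},n_{L}]$,
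\begin{equation}\label{stage} \log N_{n}(\pi_{\theta}(K)) \leq (1 - \phi^{d} + o(1))n, \qquad k \to \infty. \end{equation}
Fix the first $n_{h - 1} = 2^{-k}n$ digits of $\omega$; there are $2^{o(n)}$ ways of doing so. Let $u$ and $v$ be the sums of $\omega_{i}2^{-i}$ over $(n_{h - 1},n] \setminus F^{*}$ and $(n_{h - 1},n] \cap F^{*}$, respectively. Let $\theta^{(l)} := \sum_{t \in T_{l}} \theta_{t}2^{-t}$. By \eqref{projection}, and since $n \leq p_{k + d}$,
\begin{equation}\label{sum} \pi_{\theta}(z(\omega)) = \mathrm{const} + u + \sum_{l = k}^{k + d - 1} \theta^{(l)}v + O(2^{-n}). \end{equation}

Fix $l$ in this range, and write $p := p_{l}$. Multiplying out, $\theta^{(l)}v$ is a finite sum $\sum_{m} c_{m}2^{-m}$ with integers $0 \leq c_{m} \leq |T_{l}| \leq 2^{\beta p}$. Since $F^{*} \subset F_{l}$, we have $c_{m} = 0$ unless $m \bmod p \geq (\phi + \beta)p$. The terms with $qp \leq m < (q + 1)p$ thus add up to a multiple of $2^{1 - (q + 1)p}$ which is less than
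\begin{displaymath} 2^{\beta p} \cdot 2^{1 - (q + \phi + \beta)p} = 2^{1 - (q + \phi)p}. \end{displaymath}
The non-zero binary digits of such a number lie in $[(q + \phi)p,(q + 1)p)$. This shows that
\begin{displaymath} \theta^{(l)}v \in C(\N \setminus F_{l}) \subset C(\N \setminus F^{*}). \end{displaymath}
Also $u \in C(\N \setminus F^{*})$. So Lemma \ref{l:digits} applies to the sum in \eqref{sum}, with $G = \N \setminus F^{*}$, $M = d + 1$, and $R = n/p_{k} + 1$. By the divisibility assumptions, $|G \cap [1,n]| = (1 - \phi^{d})n$. This proves \eqref{stage}.

\emph{Conclusion.} Enumerate the admissible triples so that each occurs infinitely often. For each term of the enumeration, carry out one stage, with $k$ larger than all earlier values of $k$, and with $n_{0}$ beyond all positions used so far. Positions which are never used are left out of $F$. Then \eqref{stage} gives \eqref{goal} for every admissible triple.

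Given $\sigma \in (\tfrac{3}{4},1)$, take $d = 2$ and $\phi \in (\sqrt{1 - \sigma},\tfrac{1}{2})$. As $\beta \searrow \tfrac{1}{2} - \phi$, the number in \eqref{dimT} tends to $(1 - 2\phi)/3$. Letting $\phi \searrow \sqrt{1 - \sigma}$ proves the stated lower bound for $\Hd E(\sigma)$. Taking instead $d = 3$ and $\phi,\beta \to 0$ shows that $\Hd E(\sigma) \to 1$ as $\sigma \nearrow 1$. The proof of Theorem \ref{t:example} is complete.

\subsection{Proof of Theorem \ref{t:main}} We may assume that $K \subset [0,1)^{2}$ and $N_{t}(K) \leq C2^{st}$ for all $t \geq 0$. By reflecting $K$ and exchanging the coordinates, it is enough to treat $\theta \in [0,1)$. Fix $\kappa,\epsilon \in \{\tfrac{1}{10},\tfrac{1}{11},\ldots\}$, let $c$ be as in Proposition \ref{p:discrete}, and let $n_{i} := \lceil (1 + \epsilon)^{i} \rceil$.

Let $n = n_{i}$ be large. We first decompose $K$ as in \cite[Section 2]{Or21}. Call $Q \in \calD_{t}$, $0 \leq t \leq n$, \emph{crowded} if $N_{n}(K \cap Q) > n^{c}2^{s(n - t)}$. Let $\Omega_{i}$ be the union of the crowded squares. The maximal ones are disjoint, so
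\begin{equation}\label{crowded} \calH^{s}_{\infty}(\Omega_{i}) \lesssim n^{-c}2^{-sn}N_{n}(K) \lesssim n^{-c}. \end{equation}
Let $P_{i}$ consist of one point from each square of $\calD_{n}$ which meets $K \setminus \Omega_{i}$. This set avoids the crowded squares, and it satisfies \eqref{hyp} once $n^{c} \geq C$. Let $\Theta^{i}$ be the associated set of directions in Proposition \ref{p:discrete}. Since $\sum_{i} n_{i}^{-c} < \infty$, the set
\begin{displaymath} E_{\kappa,\epsilon} := \{\theta : \theta \in \Theta^{i} \text{ for infinitely many } i\} \end{displaymath}
has $\calH^{\kappa}_{\infty}(E_{\kappa,\epsilon}) = 0$.

Let $\theta \in [0,1) \setminus E_{\kappa,\epsilon}$, and let $A \subset K$ satisfy $\calH^{s}(A) > 0$, so that $\calH^{s}_{\infty}(A) > 0$. We claim that
\begin{equation}\label{final} \Hd \pi_{\theta}(A) \geq \frac{s - s^{2}/4 - 4\epsilon}{1 + \epsilon}. \end{equation}
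Let $u > \Hd \pi_{\theta}(A)$, and let $i_{0}$ be large. Cover $\pi_{\theta}(A)$ by dyadic intervals of lengths at most $2^{-n_{i_{0}}}$, the $u$-th powers of the lengths adding up to at most $1$. For $i \geq i_{0}$, let $A_{i}$ be the part of $A$ which projects into the intervals with length in $(2^{-n_{i + 1}},2^{-n_{i}}]$. Then
\begin{displaymath} N_{n_{i}}(\pi_{\theta}(A_{i})) \leq 2^{un_{i + 1}}. \end{displaymath}

The sets $A_{i}$ cover $A$, so there is an index $i \geq i_{0}$ with $\calH^{s}_{\infty}(A_{i}) \geq \calH^{s}_{\infty}(A)/(2i^{2})$. Write $n := n_{i}$. Since $n^{-c}$ decays exponentially in $i$, we infer from \eqref{crowded} that $\calH^{s}_{\infty}(A_{i} \setminus \Omega_{i}) \gtrsim i^{-2}$. Let $P' \subset P_{i}$ consist of the points whose $\calD_{n}$-squares meet $A_{i} \setminus \Omega_{i}$. Then $|P'| \gtrsim i^{-2}2^{sn}$. If $i_{0}$ is large enough, we have $|P'| \geq n^{-c}2^{sn}$ and $\theta \notin \Theta^{i}$. Therefore
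\begin{displaymath} 2^{(s - s^{2}/4 - 4\epsilon)n_{i}} < N_{n}(\pi_{\theta}(P')) \lesssim N_{n}(\pi_{\theta}(A_{i})) \leq 2^{un_{i + 1}}. \end{displaymath}
Letting $i_{0} \to \infty$ proves \eqref{final}. The set $E := \bigcup_{\epsilon} \bigcap_{\kappa} E_{\kappa,\epsilon}$ has Hausdorff dimension zero, and \eqref{final} holds for every $\epsilon$ when $\theta \notin E$. This proves Theorem \ref{t:main}.

\subsection{Proof of Theorem \ref{t:box}} This time, let
\begin{displaymath} p_{0} := 64, \qquad p_{k + 1} := 2^{\sqrt{p_{k}}}, \qquad n_{k} := p_{k}^{2}, \qquad q_{k} := p_{k + 1}^{3}. \end{displaymath}
Define $K := C(S) \times C(S)$, where
\begin{displaymath} S := \bigcup_{k \geq 0} \{i \in \N \cap (n_{k},n_{k + 1}] : i \bmod p_{k} < p_{k}/2\}. \end{displaymath}
Since $p_{k} = o(n_{k})$, the set $S$ has density $\tfrac{1}{2}$. The standard product inequalities give $\Hd K = \Bd K = 1$.

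Fix a dyadic rational $\tau \in (0,\tfrac{1}{2})$, let $R_{k} := \{t \in \N : t \bmod p_{k} < \tau p_{k}\}$, and set
\begin{displaymath} T := \{t \in \N : t \in R_{k} \text{ for every $k$ with } t \leq q_{k}\}. \end{displaymath}
For large $k$ we have $q_{k} < \tau p_{k + 2}$, so $T$ agrees with $R_{k} \cap R_{k + 1}$ on $(q_{k - 1},q_{k}]$. Let $m$ belong to this interval. If $m \geq \tau p_{k + 1}$, then $q_{k - 1} = o(m)$, and hence $|T \cap [1,m]| \geq (\tau^{2} - o(1))m$. If $m < \tau p_{k + 1}$, then $|T \cap (q_{k - 1},m]| \geq \tau(m - q_{k - 1}) - p_{k}$. Applying the first case at the point $q_{k - 1}$, we get the same conclusion. Thus $\Hd C(T) \geq \tau^{2} > 0$.

Let $\theta \in C(T)$ and $n \in (n_{k},n_{k + 1}]$, and write $b := \tfrac{1}{2} + \tau$. In estimating $N_{n}(\pi_{\theta}(K))$, we may drop all digits after position $n$, both from $\theta$ and from the points $z \in K$. Split $z = z_{1} + z_{2} + z_{3}$ according to whether the digit positions lie in $[1,n_{k - 1}]$, $(n_{k - 1},n_{k}]$, or $(n_{k},n]$. There are $2^{o(n)}$ possibilities for $z_{1}$.

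Since $n \leq q_{k}$, the remaining digits of $\theta$ lie in $R_{k}$. So $\pi_{\theta}(z_{3}) = \sum c_{m}2^{-m}$, where $0 \leq c_{m} \leq n + 1$, and $m$ runs over the integers $m > n_{k}$ with $m \bmod p_{k} < bp_{k}$. Because $\log n = o(p_{k})$ and $p_{k} = o(n)$, Lemma \ref{l:digits} shows that the values of $\pi_{\theta}(z_{3})$ meet at most $2^{b(n - n_{k}) + o(n)}$ intervals of $\calD_{n}$.

There are at most $2^{n_{k} + o(n)}$ possibilities for $z_{2}$. If $bn < n_{k}$, then $n \leq 2n_{k} \leq q_{k - 1}$ and $\log n = o(p_{k - 1})$. In that case the previous argument works with the period $p_{k - 1}$, and shows that the values of $\pi_{\theta}(z_{2})$ meet at most $2^{bn + o(n)}$ intervals of $\calD_{n}$. Altogether,
\begin{align*} \log N_{n}(\pi_{\theta}(K)) & \leq b(n - n_{k}) + \min\{n_{k},bn\} + o(n) \\ & \leq bn + (1 - b)\min\{n_{k},bn\} + o(n) \leq (2b - b^{2} + o(1))n. \end{align*}
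Hence $\Bd \pi_{\theta}(K) \leq 1 - (\tfrac{1}{2} - \tau)^{2}$ for all $\theta \in C(T)$. The right hand side tends to $\tfrac{3}{4}$ as $\tau \to 0$, and Theorem \ref{t:box} follows.

\end{document}
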